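\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\Fm{\mathcal{F}}
\def\G{\mathcal{G}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\sG{\mathsf{G}}
\def\sJ{\mathsf{J}}
\def\ph{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

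\begin{document}

\title{Cell decomposition of basic local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every basic local Shimura datum $(G,b,\mu)$ we construct a locally finite decomposition of the local Shimura variety into compact cells. At each finite level, finitely many $J_b(\Q_p)$-orbits of cells carry the whole compactly supported $\ell$-adic cohomology. Combined with the character formula of Hansen--Kaletha--Weinstein, this gives a Lefschetz trace formula with no hypothesis on the datum. We also show that the translates of a single domain give a locally finite decomposition only for products of Lubin--Tate, Drinfeld and trivial data. In particular the local finiteness stated by Shen for $GU(1,n-1)$ fails when $n\geq 3$. It can be restored by shrinking the translates, and we do this for all fully Hodge--Newton decomposable data.
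\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

One way to find the local Langlands and Jacquet--Langlands correspondences in the cohomology of a local Shimura variety is to count fixed points. These spaces are not compact, so one first has to cut them into compact pieces on which the group actions can be controlled.

The model is the Lubin--Tate space. The Hecke translates of the compact domain of Gross and Hopkins \cite{GH} form a locally finite covering, and a Lefschetz trace formula holds for regular elliptic elements \cite{St}, \cite{Sh2}. Fargues \cite{Fa} extended the covering to isosimple $p$-divisible groups, with a domain which need not be compact. Mieda \cite{Mi2} applied a trace formula to the tower for $GSp_4$. For the unramified group $GU(1,n-1)$ with $p>2$, the main theorem of Shen \cite[Theorem 1.2]{Sh1} states that there is a relatively compact domain whose translates under $G(\Q_p)\times J_b(\Q_p)$ form a locally finite covering. A Lefschetz trace formula is deduced from it.

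For general data two things are known. First, Mieda \cite{Mi3} and Shram \cite{Shr} have proved a conjecture of Chen--Fargues--Shen \cite{CFS}: a compact domain whose translates cover exists if and only if $(G,\mu)$ is fully Hodge--Newton decomposable. Mieda also remarks that the proof in \cite{Sh1} appears to have a gap. Second, Hansen--Kaletha--Weinstein \cite{HKW} have computed the elliptic characters of the derived isotypic parts of the cohomology. They work on $\mathrm{Bun}_G$, noting that cell decompositions of the above kind are not available in general. Their theorem does not give the trace on any compact domain.

In this article we give a cell decomposition and a trace formula which are valid for all basic data. Let $(G,b,\mu)$ be a basic local Shimura datum over $\Q_p$, with $p$ arbitrary, and put $J=J_b$. Let $\M_\infty$ be the local Shimura variety at infinite level over $C=\mathbb{C}_p$, and let $\ell\neq p$. Let $A_G$ be the maximal split central torus of $G$ and $\Pi=\{\lambda(p)\mid\lambda\in X_*(A_G)\}$. Put
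\[\sG=G(\Q_p)/\Pi,\qquad \sJ=J(\Q_p)/\Pi,\qquad M_\infty=\M_\infty/\Pi,\qquad M_K=K\backslash M_\infty .\]
The space $\M_\infty$ is a disjoint union of copies of $M_\infty$. Fix a point $o$ of the reduced building $\B$ of $G$ and let $N\subset\sG$ be its stabilizer. Every compact subgroup of $\sG$ lies in such an $N$. Fix also a compact open subgroup $J_0\subset\sJ$. A \emph{compact domain} is a quasi-compact open subspace, and a subscript $K$ denotes the image in $M_K$.

\begin{theorem}\label{A}
There are compact domains $\D_i\subset M_\infty$ $(i\geq 0)$, stable under $N\times J_0$, and a finite set $\Sigma\subset\sJ/J_0$, with the following properties for every open subgroup $K\subset N$.
\begin{enumerate}
\item We have a locally finite covering
\[M_K=\bigcup_{i\geq 0,\ g\in\sJ/J_0}g\D_{i,K},\]
and $\D_{i,K}\cap g\D_{i',K}=\emptyset$ unless $|i-i'|\leq 1$ and $g\in\Sigma$.
\item Put $M_K^{\leq i}=\sJ\cdot(\D_{0,K}\cup\dots\cup\D_{i,K})$. There is an $i_0(K)$ such that
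\[R\Gamma_c(M_K^{\leq i},\Z_\ell)\xrightarrow{\ \sim\ }R\Gamma_c(M_K,\Z_\ell)\qquad\text{for all }i\geq i_0(K).\]
\end{enumerate}
\end{theorem}

The substance is in (2). It says that $M_K$ has an open subspace which is compact modulo $\sJ$ and has the same cohomology, even when no compact fundamental domain exists.

Call an element \emph{regular elliptic} if its centralizer is an elliptic maximal torus.

\begin{theorem}\label{B}
Let $h\in N$ normalize $K$, and assume that $hK$ consists of regular elliptic elements. Let $g\in\sJ$ be regular elliptic, $\gamma=(h,g)$, and $i\geq i_0(K)$. For every sufficiently large $\gamma$-stable compact domain $V\subset M_K^{\leq i}$,
\[\Tr(\gamma\mid H_c^*(V,\Ql))=\#\Fix(\gamma\mid M_K(C)).\]
The fixed points are simple, and their number is the sum of orbital integrals \eqref{count}.
\end{theorem}

Here $H_c^*$ is the alternating sum, and ``sufficiently large'' means containing a certain compact domain. As $i$ and $V$ vary, these domains exhaust $M_K$.

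Our last theorem settles what can be done with the translates of one domain. A \emph{locally finite fundamental domain} is a relatively compact subset $\D$ of the Berkovich space of $M_\infty$ such that the sets $a\D$, $a\in\sG\times\sJ$, cover, and each compact set meets $a\D$ only for $a$ in a compact set.

\begin{theorem}\label{C}
\begin{enumerate}
\item A locally finite fundamental domain exists if and only if each $\Q_p$-simple factor of the adjoint datum is of Lubin--Tate type, of Drinfeld type, or anisotropic with $\mu$ trivial.
\item Let $(G,\mu)$ be fully Hodge--Newton decomposable. There are a compact domain $\D\subset M_\infty$, stable under $N\times J_0$, and compact domains
\[\D_a\subset a\D,\qquad a\in\sG/N\times\sJ/J_0,\]
which form a locally finite covering of $M_\infty$. They satisfy $\delta\D_a=\D_{\delta a}$ for $\delta\in N\times\sJ$, and $\D_a\cap\D_{a'}=\emptyset$ unless $a^{-1}a'$ lies in a fixed compact set.
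\item In the situation of (2), let $\gamma$ be as in Theorem \ref{B}, and let $X\subset M_K$ be open, closed and $\gamma$-stable. Then $\Tr(\gamma\mid H_c^*(V,\Ql))=\#\Fix(\gamma\mid X(C))$ for every sufficiently large $\gamma$-stable compact domain $V\subset X$.
\end{enumerate}
\end{theorem}

The covering of \cite[Theorem 1.2]{Sh1} is therefore not locally finite for $n\geq 3$. Example \ref{ex} shows this directly. Parts (2) and (3) are corrected forms of the main results of \cite{Sh1}, extended to all data for which a compact fundamental domain exists.

For tubes in formal schemes of finite type, stabilization results like Theorem \ref{A}(2) are due to Huber \cite{Hu}. We take from him the idea of pushing forward to a disc. We use no formal model of $M_K$ and no global Shimura variety. Instead we use a space of framed Breuil--Kisin--Fargues modules, which is a torsor in two ways, as in the work of Pappas--Rapoport \cite{PR}. On this space the basic locus is a tube, and the $J(\Q_p)$-torsor comes from the special fiber. The main difficulty is to obtain stabilization uniformly in the level on the side of $J$. We do this by an explicit homotopy, in the spirit of Berkovich's continuity theorem \cite{Be}.

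The proof of Theorem \ref{B} takes the character formula of \cite{HKW} as an input, and writes the trace as an orbital integral in the manner of \cite{Mi2}. The proof of Theorem \ref{C}(3) is independent of \cite{HKW} and follows the strategy of \cite{Sh1}. We do not know whether the subspace in Theorem \ref{A}(2) can be replaced by one which is stable under, and compact modulo, $\sG\times\sJ$.

Section 2 fixes notation. Sections 3 and 4 prove the first two parts of Theorem \ref{C}. Section 5 introduces the framed modules, and section 6 proves the stabilization result. The cells are constructed in section 7, and the trace formulas are proved in section 8.

\section{Local Shimura varieties and the group actions}

We refer to \cite[Lectures 23, 24]{SW} and \cite{CFS} for the following facts. The choice of sign for $\mu$ plays no role below. Let $k$ be the residue field of $C$. We write $X^{an}$ for the Berkovich topological space of $X$.

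The space $\M_\infty$ classifies modifications $f:\E_1\dashrightarrow\E_b$ of type $\mu$ on the Fargues--Fontaine curve, and $(h,g)$ acts by $f\mapsto gfh^{-1}$. The period maps
\[\pi_{dR}:M_\infty\to\Fm^a\subset\Fm,\qquad \pi_{HT}:M_\infty\to Y^b\subset Y\]
are torsors under $\sG$ and $\sJ$ respectively. Their bases are partially proper open subspaces of flag varieties. Hence each of $\sG$ and $\sJ$ acts properly on the locally compact space $M_\infty^{an}$. The map $M_K\to\Fm^a$ is \'etale. Passing to the dual datum exchanges $(G,Y)$ and $(J,\Fm)$.

For a compact domain $V\subset M_K$, the complex $R\Gamma_c(V,\Z_\ell)$ is perfect. The stabilizer of $V$ in $\sJ$ is open and acts smoothly on its cohomology. For any open $X\subset M_K$ one sets $R\Gamma_c(X,\Z_\ell)=\varinjlim_{V\subset X}R\Gamma_c(V,\Z_\ell)$; see \cite[IX.3]{FS}.

Let $T\subset G$ be an elliptic maximal torus and let $y\in Y(C)$ be fixed by $T$. The bundle attached to $y$ comes from some $b_T\in T(\breve\Q_p)$, whose Newton point is central. Thus $y\in Y^b$. A point $x\in M_\infty(C)$ over $y$ identifies $b_T$ with $b$. It gives an embedding $\iota_x:T\to J$, conjugate under $G(\breve\Q_p)$ to the inclusion, such that
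\[(t,\iota_x(t))x=x\qquad(t\in T(\Q_p)).\]
We call $(T,x)$ a \emph{special pair}. By duality, special pairs correspond bijectively, through $T'=\iota_x(T)$, to pairs $(T',x)$ where $T'\subset J$ is an elliptic maximal torus fixing $\pi_{dR}(x)$.

A regular elliptic element has the same fixed points on the flag variety as its centralizer. They are finite in number and simple. For $t\in\sG$ regular elliptic and $y\in Y^t$, put $g_{t,y}=\iota_x(t)$, which is well defined up to conjugacy. Define $h_{g,y'}\in\sG$ in the same way for $g\in\sJ$ regular elliptic and $y'\in\Fm^g$.

\section{Translates of a single domain}

\begin{example}\label{ex}
Consider the Rapoport--Zink space of \cite{Sh1} with $n\geq 3$, and use the notation of that paper. Let $E$ and $\overline E$ be the unitary $p$-divisible groups over $W(k)$ of signatures $(1,0)$ and $(0,1)$. Then $E\times\overline E^{\,n-1}$, with a quasi-isogeny of its special fiber, defines a point $x$. The quasi-split group $SU_{n-1}(\Q_p)$ is not compact, and it acts on $\overline E^{\,n-1}$ by quasi-isogenies over $W(k)$. So it is a closed subgroup of $J^{der}(\Q_p)$ which fixes the period $\pi(x)$.

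Suppose $\pi(x)\in g\pi(\D)$. Then $\pi(x)\in g'g\pi(\D)$ for all $g'\in SU_{n-1}(\Q_p)$. The fibers of $\pi$ are Hecke orbits, so $x$ lies in a cell $T.g'g\D$ for each $g'$. Since $Stab(\Lambda)$ is compact, $x$ lies in cells with infinitely many different indices.

The error is in \cite[Proposition 10.1]{Sh1}, which asserts that the tubes over the Bruhat--Tits strata are Hecke stable. Its proof shows that the new Dieudonn\'e lattice contains $p^{a_1}\Lambda^-$, whereas $p^{-a_1}\Lambda^-$ is needed.
\end{example}

Recall that a Galois orbit $\mathcal{O}$ of simple roots is \emph{distinguished} if it is the type of a maximal $\Q_p$-parabolic subgroup. Let $\omega_{\mathcal O}$ be the sum of the corresponding fundamental weights.

\begin{lemma}\label{stab}
Let $G$ be adjoint. If $\langle\mu,\omega_{\mathcal O}\rangle\in\Z$ for a distinguished orbit $\mathcal O$, then some point of $\Fm^a$ has a non-compact stabilizer in $\sJ$.
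\end{lemma}
\begin{proof}
As $\mu$ is minuscule, a simple reflection changes $\langle w\mu,\omega_{\mathcal O}\rangle$ by $0$ or $\pm1$. This integer is $\geq0$ for $w\mu$ dominant and $\leq0$ for $w\mu$ antidominant. So it vanishes for some conjugate $\mu'$ of $\mu$.

Let $G'$ be a Levi subgroup of the parabolic of type $\mathcal O$, and let $b'\in B(G',\mu')$ be basic. Its Newton point is trivial, and its Kottwitz invariant in $G$ is that of $\mu$. So we may take $b=b'$. The admissible locus of $(G',b',\mu')$ is non-empty, and its image in $\Fm^a$ is fixed pointwise by the non-trivial split torus $A_{G'}\subset J$.
\end{proof}

Consider a simple adjoint datum with $G=\Res_{F/\Q_p}H$, where $H$ is an inner form of $PGL_n$. Suppose $\mu$ is $\omega_1^\vee$ or $\omega_{n-1}^\vee$ at one embedding of $F$ and trivial at the others. The datum is of \emph{Lubin--Tate type} if $G=\Res_{F/\Q_p}PGL_n$, and of \emph{Drinfeld type} if $J=\Res_{F/\Q_p}PGL_n$.

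\begin{proof}[Proof of Theorem \ref{C}(1)]
A locally finite fundamental domain exists exactly when $\sG\times\sJ$ acts properly and cocompactly on $M_\infty^{an}$. Equivalently, $\sJ$ acts properly and cocompactly on $\Fm^{a,an}$. This condition depends only on the adjoint datum and can be tested on each simple factor. So let $G=\Res_{F/\Q_p}H$ with $H$ absolutely simple and adjoint.

If $\mu$ is trivial, then $\Fm^a$ is a point and $J=G$, so the condition says that $G$ is anisotropic. In the Lubin--Tate case $\Fm^a$ is a projective space and $\sJ$ is compact. In the Drinfeld case $\Fm^a$ is Drinfeld's space, which maps properly onto the building of $J$. This proves sufficiency.

Conversely, assume the condition holds and $\mu$ is non-trivial. By Tits' tables \cite{Ti}, the following vertices, in Bourbaki's numbering, are distinguished in every $p$-adic form:
\[\{1,n\}\text{ in }{}^2A_n\ (n\geq2),\qquad 1\text{ in }B_n\text{ and }E_7,\qquad 2\text{ in }C_n,\ D_n\text{ and }E_6 .\]
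In each case $\omega_{\mathcal O}$ lies in the root lattice. By Lemma \ref{stab}, $H$ must be the inner form of $PGL_n$ attached to a central simple algebra.

Cocompactness implies that $(G,\mu)$ is fully Hodge--Newton decomposable, by \cite{Mi3} or \cite{Shr} together with \cite[Theorem 6.1]{CFS}. Besides the Lubin--Tate and Drinfeld types, the classification \cite[Theorem 3.5]{GHN} leaves two cases of inner type $A$.
\begin{itemize}
\item $H$ is split, and $\mu$ is $\omega_1^\vee$ at one embedding and $\omega_{n-1}^\vee$ at another.
\item $n=4$, the algebra has index at most $2$, and $\mu$ is $\omega_2^\vee$ at one embedding.
\end{itemize}
The orbit of the vertex $1$, respectively $2$, is distinguished and has $\langle\mu,\omega_{\mathcal O}\rangle=1$. So Lemma \ref{stab} excludes both cases.
\end{proof}

\section{Shrinking the translates in the fully Hodge--Newton decomposable case}

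We use a convex function of Kempf--Ness type on the building; compare \cite{PV}.

\begin{proof}[Proof of Theorem \ref{C}(2)]
Under our assumption $Y^b$ is the semi-stable locus of $Y$ \cite[Theorem 1.1]{Sh3}. By Totaro's theorem \cite[\S9.7]{DOR}, this locus is given by the Hilbert--Mumford inequalities for the $\Q_p$-rational cocharacters of $G^{ad}$, with respect to a suitable equivariant embedding $Y\subset\mathbb P(W_C)$. We may take for $W$ a faithful $\Q_p$-representation of $G^{ad}$.

By \cite{La} there is an equivariant family of norms $\|\cdot\|_z$ on $W$, $z\in\B$, with the following property. On the apartment of a maximal split torus, all the norms are diagonal in one basis of weight vectors, and the logarithm of the norm of a basis vector is affine, with linear part given by its weight. For $y\in Y^{an}$, represented by a vector $\tilde y$, put
\[f_y(z)=\log\big(\|\tilde y\|_z/\|\tilde y\|_o\big).\]
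This is continuous in $(y,z)$. On each apartment it is a maximum of affine functions, so it is convex in $z$. The point $y$ is semi-stable if and only if $f_y$ has asymptotic slope $\geq0$ on every ray. Only finitely many sets of weights can occur in $\tilde y$. Hence there is an $\epsilon>0$ such that, for each unstable $y$, some unit speed ray has asymptotic slope $<-\epsilon$. The set
\[E=\{(y,z)\in Y^{an}\times\B\mid f_y(z')\geq f_y(z)-\epsilon\,d(z,z')\text{ for all }z'\in\B\}\]
is therefore contained in $Y^{b,an}\times\B$. It is closed in $Y^{an}\times\B$ and $\sG$-stable, so $\sG$ acts on it properly and cocompactly. Consequently $\sG\times\sJ$ acts properly and cocompactly on its inverse image $\tilde E\subset M_\infty^{an}\times\B$.

For $y$ semi-stable, the function $f_y(z)+\epsilon\sqrt{1+d(o,z)^2}$ is strictly convex and tends to $\infty$ on every ray. As $\B$ is locally compact, it has a unique minimum point $z(y)$. Its values on a small sphere around $z(y)$ exceed its value at $z(y)$. This remains true when $y$ is slightly perturbed, and then convexity keeps the minimum inside the sphere. So $z(y)$ is continuous in $y$. It is $N$-equivariant, and $(y,z(y))\in E$ because the added term is $\epsilon$-Lipschitz. We obtain a continuous $N\times\sJ$-equivariant section
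\[s:M_\infty^{an}\to\tilde E,\qquad x\mapsto(x,z(\pi_{HT}(x))).\]

Choose $N\times J_0$-stable sets $\Omega\subset\Omega'\subset\tilde E$, where $\Omega$ is compact with translates covering $\tilde E$, and $\Omega'$ is open and relatively compact. Let $\D$ be an $N\times J_0$-stable compact domain containing the projection of $\Omega'$. For one index $a$ in each $N\times\sJ$-orbit, choose a compact domain $\D_a\subset s^{-1}(a\Omega')$ which is a neighborhood of the compact set $s^{-1}(a\Omega)$. After taking a finite union of translates, we may assume it is stable under the stabilizer of $a$ in $N\times\sJ$, which is compact. Define the other $\D_a$ by equivariance.

These domains cover, and $\D_a\subset a\D$. If $\D_a$ meets $\D_{a'}$, then $a\Omega'$ meets $a'\Omega'$. By properness, $a^{-1}a'$ then lies in a fixed compact set. Local finiteness follows.
\end{proof}

\section{Framed Breuil--Kisin--Fargues modules}

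From now on the basic datum is arbitrary. We regard all spaces as $v$-sheaves on affinoid perfectoid spaces $\Spa(R,R^+)$ over $C^\flat$. Fix a pseudo-uniformizer $\varpi\in C^\flat$ and a generator $\xi$ of the kernel of $W(O_{C^\flat})\to O_C$. Put $\bar R=R^+/R^{\circ\circ}$. A bar denotes reduction modulo $R^{\circ\circ}$.

Let $\G$ be the parahoric group scheme attached to $o$. For a perfect ring $B$ put
\[L(B)=\G(W(B)),\qquad L^{(m)}(B)=\ker\big(\G(W(B))\to\G(W_m(B))\big).\]
For $m\geq1$, formal coordinates at the identity identify the scheme $L^{(m)}$ with an infinite perfect affine space. We also view $L$ and $L^{(m)}$ as $v$-sheaves, by evaluating on $R^+$. Then $L^{(m)}$ is an infinite closed polydisc, so it is $\F_\ell$-acyclic. The groups $K_m=L^{(m)}(\F_p)$ form a basis of open normal subgroups of $N$.

We shall use the following known results. The spaces $\Y_I$ are those of \cite{SW}.
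\begin{itemize}
\item[(a)] The stack of $\G$-shtukas over $C$ bounded by $\mu$ is $[Y/K_0]$. The space $\M_{K_m}$ classifies such shtukas, with a level $m$ structure and an isomorphism with $b$ over $\Y_{[s,\infty)}$ for large $s$ (\cite[Lecture 23]{SW}, \cite[\S2.5]{PR}).
\item[(b)] Let $C'|C^\flat$ be complete and algebraically closed. Every $\G$-torsor on the punctured spectrum of $W(O_{C'})$ is trivial \cite{An}. With Fargues' theorem \cite[Theorem 14.1.1]{SW}, this shows that every $\G$-shtuka over $C'$ is given by some $\Phi\in\G(W(O_{C'})[1/\xi])$. Isomorphisms are given by $\ph$-conjugation under $\G(W(O_{C'}))$.
\item[(c)] If $R^+=R^\circ$, a morphism over $\Y_{[s,\infty)}$ between free $\ph$-modules on $\Y_{[s,\infty]}$ extends uniquely to $\Y_{[s,\infty]}$ \cite[\S2.1]{PR}. In particular it has a reduction over $W(R^\circ/R^{\circ\circ})[1/p]$.
\item[(d)] The Witt vector affine flag variety of $\G$ is ind-proper \cite{Zh}. So for a valuation ring $k'^+\supset k$ of an algebraically closed field $k'$,
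\[G(W(k')[1/p])=G(W(k'^+)[1/p])\cdot\G(W(k')).\]
\item[(e)] For a $G$-isocrystal on a perfect affine $k$-scheme, the locus where its class is the basic class $[b]$ is the zero set of a finitely generated ideal \cite[\S3]{RR}. On this locus, its isomorphisms with $b$ form a pro-\'etale $J(\Q_p)$-torsor (\cite[Theorem I.2.1]{FS}, \cite[Theorem 2.11]{HK}).
\end{itemize}
We also note the elementary equalities
\begin{equation}\label{int}
W(R^+)[1/\xi]\cap B_{dR}^+=W(R^+)=\{w\in W(R^\circ)\mid\bar w\in W(\bar R)[1/p]\}.
\end{equation}

Choose a closed embedding $\G\subset SL_d$ over $\Z_p$. After adding its finitely many twists by $N$, we may assume that this representation is $N$-invariant up to isomorphism. Let $Y'$ be the Schubert variety in the $B_{dR}^+$-Grassmannian which bounds the Frobenius of our shtukas. Since $\mu$ is minuscule, it is a flag variety. Choose $e\geq0$ such that $\xi^e\Phi$ is integral for every $\Phi\in G(B_{dR})$ with class in $Y'$. The functor
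\[B\mapsto\{\Phi\in\G(W(B)[1/\xi])\mid\xi^e\Phi\in M_d(W(B))\}\]
on perfect $O_{C^\flat}$-algebras is represented by a ring $\A$. As a perfect algebra, $\A$ is generated by the Witt coordinates of the entries of $\xi^e\Phi$. Put
\[\X(R,R^+)=\{\Phi\in\G(W(R^+)[1/\xi])\mid\Phi\,G(B_{dR}^+)\in Y'\}.\]
By \eqref{int}, $\X$ lies in the generic fiber of $\A$. There it is cut out by successive Zariski closed conditions and an open and closed condition \cite[\S\S19.1, 19.2]{SW}. So $\X$ is affinoid perfectoid.

\begin{lemma}\label{smooth}
The map $\X\to Y'$ is a torsor for right multiplication by $L$. For this action, $\X/L^{(m)}$ is a spatial diamond, separated and $\ell$-cohomologically smooth over $C^\flat$.
\end{lemma}
\begin{proof}
By \eqref{int}, $\X\times L=\X\times_{Y'}\X$. The map is quasi-compact, so surjectivity can be checked on geometric points $\Spa(C',C'^+)$ \cite[Lemma 12.11]{Sc}. Beauville--Laszlo gluing and (b) lift such a point of $Y'$ to some $\Phi$ over $O_{C'}$. By (d), we can multiply $\Phi$ on the right by an element of $L(O_{C'})$ so that $\bar\Phi$ is defined over $C'^+/C'^{\circ\circ}$. By \eqref{int}, $\Phi$ is then defined over $C'^+$.

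Let $\mathbb L_m(R,R^+)=\G(W_m(R))$. This is the diamond of a smooth rigid group over $C^\flat$, and $L/L^{(m)}$ is a quasi-compact open subgroup. As $\xi$ is a unit in $W(R)$, reducing $\Phi$ modulo $p^m$ gives an equivariant map
\[\X/L^{(m)}\to Y'\times\mathbb L_m .\]
Locally on $Y'$ for the $v$-topology, it is a translate of the inclusion $L/L^{(m)}\subset\mathbb L_m$. Hence it identifies $\X/L^{(m)}$ with a quasi-compact open subspace of $Y'\times\mathbb L_m$.
\end{proof}

The group $L$ also acts by $\ph$-conjugation, $\Phi\mapsto l^{-1}\Phi\ph(l)$, and $N$ acts by conjugation. Let $Z\subset\Spec(\A\otimes k)$ be the reduced locus where the class of $\Phi$ is $[b]$. It is stable under both actions. Actions of affine group schemes on coordinate rings are locally finite, and $K_0$ has finite index in $N$. So by (e) there is a finite-dimensional $\F_p$-subspace $P\subset\A$ which contains $\varpi$, is stable under both actions, and has zero set $Z$.

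The function $|P|=\max_{f\in P}|f|$ on $\X$ is invariant under both actions. From now on $r$ denotes an element of $|C^{\flat\times}|$ with $r<1$, and a subscript $r$ denotes the open locus $|P|\leq r$. Put $\X^b=\bigcup_r\X_r$. This is the locus where $\bar\Phi\in Z(\bar R)$.

Let $\T\to Z$ be the torsor of (e). Its fiber over $\Phi\in Z(B)$ is
\[\{u\in G(W(B)[1/p])\mid\Phi=u^{-1}b\,\ph(u)\}.\]
For $J'\subset J(\Q_p)$ compact open, $\T/J'$ is a separated \'etale $Z$-scheme, by descent. So $\T=\varprojlim\T/J'$ is a separated scheme. Let $\N_m$ be the $v$-sheaf associated with the set of triples $(\Phi,u,\eta)$ such that
\[\Phi\in\X^b(R,R^+),\qquad u\in\T(\bar R)\text{ lies over }\bar\Phi,\qquad\eta\in\G(W_m(R)),\quad\Phi\ph(\eta)=\eta .\]
Elements $j\in J(\Q_p)$ and $l\in L$ act by
\[j(\Phi,u,\eta)=(\Phi,ju,\eta),\qquad(\Phi,u,\eta)\cdot l=(l^{-1}\Phi\ph(l),\,u\bar l,\,l^{-1}\eta).\]
An element $\nu\in G(\Q_p)$ fixing $o$ sends the triple to $(\nu\Phi\nu^{-1},u\nu^{-1},\nu\eta\nu^{-1})$.

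\begin{proposition}\label{torsor}
There is an $L$-torsor $\N_m\to\M_{K_m}$, compatible with these actions.
\end{proposition}
\begin{proof}
By (a), $\Phi$ defines a quasi-compact map $q:\X\to[Y/K_0]$. At a geometric point of rank one, the associated bundle is isomorphic to some $\E_{b'}$, and (c) shows that $\bar\Phi$ has class $[b']$. Hence $q^{-1}([Y^b/K_0])=\X^b$.

Let $\Spa(R,R^+)$ be strictly totally disconnected and $\Phi\in\X^b(R,R^+)$. The pair $(R^+,R^{\circ\circ})$ is henselian, so \'etale covers of $\bar R$ split, and $\T$ is trivial over $\bar R$. The rings $\bar R$, $R^\circ/R^{\circ\circ}$ and $R$ have the same idempotents. Therefore
\begin{equation}\label{same}
\text{$\T$ has the same sections over $\bar R$ and over $R^\circ/R^{\circ\circ}$.}
\end{equation}
By (c) and \eqref{same}, an isomorphism of $\Phi$ with $b$ over $\Y_{[s,\infty)}$ reduces to some $u\in\T(\bar R)$. This is a functorial map of $J(\Q_p)$-torsors, hence an isomorphism. The elements $\eta$ are the level $m$ structures. So we obtain, equivariantly,
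\[\N_m=\X^b\times_{[Y^b/K_0]}\M_{K_m}.\]

It remains to show that $\X^b\to[Y^b/K_0]$ is an $L$-torsor. Take $\Phi,\Phi'\in\X^b(R,R^+)$ with $R$ as above. An isomorphism between their shtukas is determined by its completion $l\in\G(W(R))$ along $p=0$. By (b), applied at each point of rank one, $l\in\G(W(R^\circ))$. If $u\in\T(\bar R)$ lies over $\bar\Phi$, then $u\bar l$ lies over $\bar\Phi'$, so it is defined over $\bar R$ by \eqref{same}. Now \eqref{int} gives $l\in L(R^+)$.

Surjectivity can again be checked on geometric points $\Spa(C',C'^+)$. By (b) we get $\Phi$ over $O_{C'}$, and $\bar\Phi=u^{-1}b\ph(u)$ for some $u$ over the residue field. By (d), after a $\ph$-conjugation under $L(O_{C'})$, the element $u$ is defined over $C'^+/C'^{\circ\circ}$. So is $\bar\Phi$, and $\Phi$ is defined over $C'^+$ by \eqref{int}.
\end{proof}

\section{The cohomology of tubes near the boundary}

\begin{definition}
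An increasing family $(X_r)_{r<1}$ is \emph{stationary} if the restriction maps $H^a(X_{r'},\F_\ell)\to H^a(X_r,\F_\ell)$ are bijective in all degrees $a$, whenever $r\leq r'$ are close enough to $1$.
\end{definition}

\begin{lemma}\label{disc}
Let $X$ be a spatial diamond, separated and $\ell$-cohomologically smooth over $C^\flat$. Let $P\subset\mathcal O^+(X)$ be a finite set containing $\varpi$. Then the family $X_r=\{|P|\leq r\}$ is stationary.
\end{lemma}
\begin{proof}
Let $\mathbb B$ be the closed unit disc over $C^\flat$, with coordinate $z$. The projection
\[q:\mathcal Z=\{(x,z)\in X\times\mathbb B\mid|P(x)|\leq|z|\}\to\mathbb B\]
is quasi-compact and cohomologically smooth. Let $\omega$ denote the dualizing complex of $X$, which is invertible, and also its pullbacks. By \cite[Proposition 23.12]{Sc}, $\mathcal K=Rq_!\omega$ is constructible. So its cohomology sheaves are locally constant on the pieces of a finite constructible partition of $\mathbb B$.

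The constructible sets $\{r\leq|z|<1\}$ decrease, and their intersection is a single point of rank two. By compactness of the constructible topology, one of them, say $\{r_*\leq|z|<1\}$, lies in one piece of the partition.

Let $r_*\leq r\leq r'<1$, and let $I$ be the annulus $r\leq|z|\leq r'$. The open inclusion $X_r\times I\subset\mathcal Z|_I$ gives a map from the constant complex $R\Gamma_c(X_r,\omega)$ to $\mathcal K|_I$. Its cone has locally constant cohomology sheaves, and it vanishes at a classical point with $|z|=r$. Since $I$ is connected, the cone is zero. At a classical point with $|z|=r'$ this says that $R\Gamma_c(X_r,\omega)\to R\Gamma_c(X_{r'},\omega)$ is an isomorphism. Now take duals.
\end{proof}

Take $m\geq1$ so large that the elements of $P$ depend only on $\xi^e\Phi$ modulo $p^m$. They are then invariant under left and right multiplication by $L^{(m)}$. For $U\subset\T$ open, let $\N_m(U)\subset\N_m$ be the open subspace where $u\in U$.

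Suppose $U$ is affine. For small $J'$ it is the inverse image of an affine open $U/J'\subset\T/J'$. Lift the \'etale $\mathcal O(Z)$-algebra $\mathcal O(U/J')$ to an \'etale $\A$-algebra $\A'$. Let $X'$ classify a point $\Phi\in\X(R,R^+)$, a level structure $\eta$, and a homomorphism of $\A$-algebras $\A'\to R^+$. Then $X'$ is affinoid perfectoid and \'etale over $\X$. Note that we do not restrict to $\X^b$ here. Since $(R^+,R^{\circ\circ})$ is henselian,
\begin{equation}\label{lift}
X'_r=\N_m(U)_r/J'\qquad\text{for all }r<1 .
\end{equation}
Passing to the limit over $J'$ shows that $\N_m(U)_r$ is affinoid perfectoid.

The point of the next lemma is that the subgroup does not depend on $r$.

\begin{lemma}\label{homotopy}
Let $U$ be affine. There is an open subgroup $J'\subset J(\Q_p)$ which stabilizes $U$ and acts trivially on $H^a(\N_m(U)_r,\F_\ell)$ for all $a$ and all $r<1$.
\end{lemma}
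\begin{proof}
Choose $c$ such that $p^cu$ and $p^cu^{-1}$ are integral for the universal $u$ over $U$. Choose $m'\geq m+de$ such that $U$ is stable under $L^{(m')}$. This is possible because $U$ is quasi-compact and the groups $L^{(m')}$ have trivial intersection. Let $J'$ be an open subgroup which stabilizes $U$ and lies in $1+p^{m'+2c}M_d(W(k))$. Take $j\in J'$.

Write $\N_m(U)_r=\Spa(R,R^+)$, with universal point $x=(\Phi,u,\eta)$. Then $u^{-1}ju\in L^{(m')}(\bar R)$. Lift it to $l\in L^{(m')}(R^+)$. From $jb=b\ph(j)$ we get
\begin{equation}\label{rel}
u\bar l=ju,\qquad\bar\Phi^{-1}\,\bar l\,\bar\Phi=\ph(\bar l).
\end{equation}
Let $l_t\in L^{(m')}(R^+[t^{1/p^\infty}])$ be the straight line from $l_0=1$ to $l_1=l$ in the affine space $L^{(m')}$. The matrices $p^e\bar\Phi$ and $p^{(d-1)e}\bar\Phi^{-1}$ are integral. Therefore
\[\bar\Phi^{-1}\,\bar l_t\,\bar\Phi\in L^{(m)}(\bar R[t^{1/p^\infty}]).\]
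Lift this element to $l'_t\in L^{(m)}(R^+[t^{1/p^\infty}])$. By \eqref{rel} we can arrange that $l'_0=1$ and $l'_1=\ph(l)$, by adding to each coordinate a linear polynomial in $t$ with coefficients in $R^{\circ\circ}$.

Put $\Phi_t=l_t^{-1}\Phi\,l'_t$. Then $\bar\Phi_t=\bar\Phi$, we have $\Phi_t\equiv\Phi$ modulo $p^m$, and $f(\Phi_t)=f(\Phi)$ for $f\in P$. Hence
\[t\mapsto(\Phi_t,ju,\eta)\qquad\text{and}\qquad t\mapsto x\cdot l_t\]
are both morphisms $\N_m(U)_r\times\mathbb B\to\N_m(U)_r$. The first joins $jx$ to $x\cdot l$, and the second joins $x$ to $x\cdot l$. The disc $\mathbb B$ is $\F_\ell$-acyclic, so the sections $t=0$ and $t=1$ induce the same map on cohomology. Thus $j$ acts trivially.
\end{proof}

\begin{proposition}\label{stat}
For every quasi-compact open $U\subset\T$, the family $\N_m(U)_r$ is stationary.
\end{proposition}
\begin{proof}
Since $\T$ is separated, the Mayer--Vietoris spectral sequence reduces us to $U$ affine. Take a small pro-$p$ group $J'$ as in Lemma \ref{homotopy}. By that lemma and \eqref{lift},
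\[H^a(\N_m(U)_r,\F_\ell)=H^a(\N_m(U)_r,\F_\ell)^{J'}=H^a(X'_r,\F_\ell)\qquad\text{for all }r<1 .\]
We have $\X=\varprojlim\X/L^{(m'')}$, for the action by right multiplication. So $X'$ is the pullback of a quasi-compact separated \'etale space $X''$ over $\X/L^{(m'')}$, for some $m''\geq m$ \cite[Proposition 11.23]{Sc}. The functions in $P$ descend to $X''$. The map $X'_r\to X''_r$ is a torsor under the acyclic group $L^{(m'')}$, so it induces an isomorphism on cohomology, by base change \cite[Proposition 17.6]{Sc}. Finally $(X''_r)$ is stationary by Lemmas \ref{smooth} and \ref{disc}.
\end{proof}

\section{Locally finite cell decompositions}

For a rational character $\chi$ of $G$, the valuation of $\chi(u)$ is locally constant and $L$-invariant on $\T$. So $\T$ is $L$-equivariantly a disjoint union of copies of $\T/\Pi$.

Let $U\subset\T/\Pi$ be open, quasi-compact, and stable under $L$ and $N$. By Proposition \ref{torsor}, it defines an $N$-stable open subspace $]U[\ \subset M_\infty$, its \emph{tube}. The conditions $|P|\leq r$ and $|P|\geq r$ also descend to $M_\infty$. The $]U[_r$ are compact domains which exhaust $]U[$.

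\begin{proposition}\label{tube}
Let $K\subset N$ be open. For $r\leq r'$ close enough to $1$,
\[R\Gamma_c(\,]U[_{r,K},\Z_\ell)\xrightarrow{\ \sim\ }R\Gamma_c(\,]U[_{r',K},\Z_\ell).\]
\end{proposition}
\begin{proof}
Choose a large $m$ with $K_m\subset K$, and view $U$ inside $\T$. The \v Cech nerve of the torsor $\N_m(U)_r\to\,]U[_{r,K_m}$ has terms $\N_m(U)_r\times L^s$. By base change, their cohomology is
\[R\Gamma(\N_m(U)_r,\F_\ell)\otimes R\Gamma(L^s,\F_\ell).\]
So Proposition \ref{stat} and $v$-descent show that $]U[_{r,K_m}$ is stationary. By the Hochschild--Serre spectral sequence for $K/K_m$, so is $]U[_{r,K}$. These are smooth separated rigid spaces, so Poincar\'e duality gives the assertion with coefficients in $\F_\ell$. The complexes over $\Z_\ell$ are perfect, and Nakayama's lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
As $Z$ is quasi-compact, some quasi-compact open $U\subset\T/\Pi$ maps onto $Z$. Its saturation under $L$, $N$ and $J_0$ is still open and quasi-compact, so we may assume $U$ stable under these groups. The translates $gU$, $g\in\sJ/J_0$, cover $\T/\Pi$. The set
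\[\Sigma=\{g\in\sJ/J_0\mid U\cap gU\neq\emptyset\}\]
is the continuous image of the quasi-compact scheme $U\times_ZU$, so it is finite.

Choose $r_0<r_1<\cdots$ tending to $1$, and define
\[\D_0=\,]U[_{r_0},\qquad\D_i=\,]U[\ \cap\ \{r_{i-1}\leq|P|\leq r_i\}\quad(i\geq1).\]
The function $|P|$ is invariant under $N\times\sJ$, so (1) follows.

For a finite non-empty set $S\subset\sJ/J_0$, put $U_S=\bigcap_{g\in S}gU$ and $E_{i,S}=\,]U_S[_{r_i,K}$. The $E_{i,S}$ are the finite intersections in the covering of $M_K^{\leq i}$ by the translates of $]U[_{r_i,K}$. There is a spectral sequence, compatible with change of $i$,
\begin{equation}\label{cech}
E_1^{-s,a}=\bigoplus_{|S|=s+1}H_c^a(E_{i,S},\Z_\ell)\otimes\det(\Z^S)\ \Longrightarrow\ H_c^{a-s}(M_K^{\leq i},\Z_\ell).
\end{equation}
Since $\Sigma$ is finite, the sets $S$ with $U_S\neq\emptyset$ fall into finitely many $\sJ$-orbits. Apply Proposition \ref{tube} to one $U_S$ in each orbit. We get an $i_0(K)$ beyond which the transition maps on the $E_1$-pages are isomorphisms. The same then holds for the abutments. Their colimit is the cohomology of $M_K$, which proves (2).
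\end{proof}

\section{Cohomological application: the Lefschetz trace formula}

Fix an isomorphism $\Ql\simeq\mathbb C$ and Haar measures on $\sG$ and $\sJ$. These groups have compact center. For $t$ regular elliptic in either group, we put $O_t(f)=\int f(xtx^{-1})\,dx$, the integral being over the whole group. Write $\Theta_\rho$ for the character of a representation $\rho$.

Let $\gamma=(h,g)$ be as in Theorem \ref{B}, and put $f=1_{hK}/\vol(K)$. A fixed point of $\gamma$ on $M_K$ lies over some $y'\in\Fm^g$. It is simple, because $M_K\to\Fm$ is \'etale. Choose $x\in M_\infty(C)$ over $y'$, so that $(t,g)x=x$ with $t=h_{g,y'}$. For $v\in\sG$, the image of $(v,1)x$ in $M_K$ is fixed by $\gamma$ if and only if $vtv^{-1}\in hK$. Hence, as in \cite{St} and \cite{Sh1},
\begin{equation}\label{count}
\#\Fix(\gamma\mid M_K(C))=\sum_{y'\in\Fm^g}O_{h_{g,y'}}(f).
\end{equation}

For an irreducible smooth representation $\rho$ of $\sJ$, put
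\[H[\rho]=\sum_a(-1)^a\varinjlim_{K'}\mathrm{Ext}^a_{\sJ}\big(R\Gamma_c(M_{K'},\Ql),\rho\big).\]
These Ext groups are the same as those for $\M_{K'}$ and $J(\Q_p)$. By \cite{FS}, $H[\rho]$ is a virtual representation of $\sG$ of finite length. The unconditional character formula \cite[Theorem 6.5.2]{HKW} reads, for minuscule $\mu$ and with the shift by the dimension removed,
\begin{equation}\label{hkw}
\Theta_{H[\rho]}(t)=\sum_{y\in Y^t}\Theta_\rho(g_{t,y})\qquad(t\in\sG\text{ regular elliptic}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Write $E_S=E_{i,S}$, and consider only those $S$ with $U_S\neq\emptyset$. Each $E_S$ is stable under $h$. The stabilizer $\sJ_S$ of $S$ is compact and open. For $j\in\sJ_S$ put
\[\tau_S(j)=(-1)^{|S|-1}\,\mathrm{sgn}(j|S)\,\Tr\big((h,j)\mid H_c^*(E_S,\Ql)\big).\]
Extend $\tau_S$ by zero, and define $\phi=\sum_S\tau_S/\vol(\sJ_S)$, where $S$ runs over representatives of the $\sJ$-orbits. Then $\phi\in C_c^\infty(\sJ)$.

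\emph{Step 1: the trace is an orbital integral.} As $g$ is regular elliptic, the set $\{x\mid x^{-1}gx\in\sJ_S\}$ is compact. So only finitely many $S$ are stable under $g$. Let $V\subset M_K^{\leq i}$ be a $\gamma$-stable compact domain containing the corresponding $E_S$. Consider the analogue of \eqref{cech} for $V$, whose terms are the cohomology groups of the $V\cap E_S$. The summands with $gS\neq S$ are moved by $\gamma$, so they do not contribute to the trace. Therefore
\begin{equation}\label{orb}
\Tr(\gamma\mid H_c^*(V,\Ql))=\sum_{gS=S}\tau_S(g)=O_g(\phi).
\end{equation}

\emph{Step 2: the traces of $\phi$.} Over $\Ql$, the terms of \eqref{cech} are finite sums of representations compactly induced from the groups $\sJ_S$. In particular they are projective. By Frobenius reciprocity, precomposition with $h$ has trace $\Theta_{\rho^\vee}(\phi)$ on
\[R\mathrm{Hom}_{\sJ}\big(R\Gamma_c(M_K^{\leq i},\Ql),\rho\big).\]
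By Theorem \ref{A}(2) we may replace $M_K^{\leq i}$ by $M_K$ here. So this number is the trace of $h^{-1}$ on $H[\rho]^K$. Apply \eqref{hkw}, use $\Theta_\rho(j^{-1})=\Theta_{\rho^\vee}(j)$, and replace $\rho$ by $\rho^\vee$. We get
\begin{equation}\label{spec}
\Theta_\rho(\phi)=\int_{\sG}f(t)\sum_{y\in Y^t}\Theta_\rho(g_{t,y})\,dt .
\end{equation}

\emph{Step 3: comparison.} The right side of \eqref{count} is a locally constant class function of the regular elliptic element $g$. On each elliptic torus it has compact support in the regular set. So it equals $O_g(\phi')$ for some $\phi'\in C_c^\infty(\sJ)$ supported on regular elliptic elements.

There are finitely many $\sG\times\sJ$-orbits of special pairs $(T,x)$. By section 2 they correspond both to the $\sG$-orbits of pairs $(T,y)$ with $y\in Y^T$, and to the $\sJ$-orbits of pairs $(T',y')$ with $y'\in\Fm^{T'}$. The stabilizer of $(T,x)$ projects isomorphically onto the stabilizers of $(T,y)$ and of $(T',y')$. Let $w_{T,x}$ be the index of $\mathsf T=T(\Q_p)/\Pi$ in this group. The embedding $\iota_x$ preserves the Weyl discriminant $D$.

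Apply Weyl's integration formula on $\sG$ to the right side of \eqref{spec}, and on $\sJ$ to $\Theta_\rho(\phi')$. With $\vol(\mathsf T)=1$, both become
\[\sum_{(T,x)}\frac1{w_{T,x}}\int_{\mathsf T}|D(t)|\,O_t(f)\,\Theta_\rho(\iota_x(t))\,dt .\]
Thus $\phi-\phi'$ has trace zero on every irreducible representation. Kazhdan's density theorem \cite[Theorem 0]{Ka} says that such a function has vanishing regular orbital integrals. (It passes from $J(\Q_p)$ to $\sJ$ by unramified twisting.) So $O_g(\phi)=O_g(\phi')$, and the theorem follows from \eqref{orb} and \eqref{count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(3)]
Suppose the image of $x\in\D_a^{an}$ in $M_K^{an}$ is fixed by $\gamma$. Then $(t,g)x=x$ for some $t\in hK$, so $\D_a$ meets $\D_{(t,g)a}$. By part (2), $a^{-1}(t,g)a$ lies in a fixed compact set. Since $hK\times\{g\}$ is a compact set of regular elliptic elements, this leaves only finitely many $a$. Hence the fixed set of $\gamma$ on $X^{an}$ is compact.

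Let $V\subset X$ be a $\gamma$-stable compact domain which is a neighborhood of this set. Its closure $\overline V$ in the partially proper adic space $X$ is a compactification of $V$. For $x\in\overline V\setminus V$, the points $x$ and $\gamma x$ have different images in $X^{an}$. The fibers over these images are disjoint closed subsets of $\overline V$. By quasi-compactness they lie in disjoint closed constructible subsets.

This separation property is the hypothesis of Mieda's theorem \cite[Theorem 3.13]{Mi1}. It gives $\Tr(\gamma\mid H_c^*(V,\Ql))=\#\Fix(\gamma\mid V)$, with multiplicities. The fixed points are simple and all lie in $V$, which completes the proof.
\end{proof}

\end{document}
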